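\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{AI}{AI usage disclosure}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dive}{div}

\title{Sharp projection estimates for immersed submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A07 (primary), 53A10, 53C65, 52A39 (secondary)}
\keywords{Mean curvature, intrinsic volumes, Lipschitz maps, immersed submanifolds, minimal submanifolds}

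\begin{document}
\begin{abstract}
We prove a sharp inequality in every dimension and codimension whose first case is the diameter and mean-width estimate of Topping and Miura. For a compact immersed $m$-manifold, the total mean curvature and the boundary volume bound the mean $(m-1)$-dimensional projection volume of every $1$-Lipschitz image. All convex hypersurfaces are extremal. The same holds for the higher-order mean curvatures of arbitrary immersed solids. In particular, no intrinsic volume can increase under a $1$-Lipschitz surjection between convex bodies.
\end{abstract}
\maketitle

\section{Introduction}

Topping's diameter conjecture \cite{Topping1998} was settled in 2026, by Topping \cite{Topping2026} for embedded surfaces and by Miura \cite{Miura2026} for immersed ones. For an immersion $f:\Sigma\to\R^3$ of a compact connected surface, their result reads
\begin{equation}\label{eq:TM}
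\diam(f(\Sigma))<\frac1{2\pi}\int_{\Sph^2}W_{f(\Sigma)}\,d\HH^2
\leq\frac1\pi\int_\Sigma|\mathbf H_f|\,d\mu_f+\frac12\operatorname{Length}(\partial\Sigma),
\end{equation}
where $W_{f(\Sigma)}(e)$ is the width in direction $e$. We keep their normalization $\mathbf H_f=\frac1m\Delta f$ in dimension $m$.

In dimension $m$ the right-hand side scales like an $(m-1)$-dimensional volume, so widths should be replaced by volumes of projections. We prove the resulting sharp inequality in all dimensions and codimensions. It remains true after an arbitrary nonlinear contraction of $f(\Sigma)$.

Manifolds and immersions are smooth, and need not be connected or orientable. Lipschitz constants refer to Euclidean distances. Let $\omega_d$ be the volume of the unit $d$-ball. For a compact set $K\subset\R^n$, put
\[
\V_d(K)\coloneqq\binom nd\frac{\omega_n}{\omega_d\,\omega_{n-d}}\int_{G(n,d)}\HH^d(\pi_EK)\,dE,
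\]
where $\pi_E$ is the orthogonal projection onto $E$ and $dE$ is the invariant probability measure on the Grassmannian. By Kubota's formula \cite{Schneider}, $\V_d$ agrees with the intrinsic volume $V_d$ on convex sets. It does not depend on the ambient dimension, see \eqref{eq:gauss}, and it is Lebesgue measure on subsets of $\R^d$. The middle term of \eqref{eq:TM} is $\V_1(f(\Sigma))$.

The following is the main theorem.

\begin{theorem}\label{thm:main}
Let $f:\Sigma\to\R^n$ be an immersion of a compact $m$-manifold, $m\geq2$, with or without boundary. Then every $1$-Lipschitz map $\phi:f(\Sigma)\to\R^{n'}$ satisfies
\begin{equation}\label{eq:main}
\V_{m-1}\bigl(\phi(f(\Sigma))\bigr)\leq\frac m{2\pi}\int_\Sigma|\mathbf H_f|\,d\mu_f+\frac12\Vol(\partial\Sigma).
\end{equation}
In particular, the right-hand side bounds $\V_{m-1}(f(\Sigma))$ and the volume of every $1$-Lipschitz image of $f(\Sigma)$ in $\R^{m-1}$.
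\end{theorem}

Neither coefficient can be lowered. With $\phi=\mathrm{id}$, equality holds for every closed convex hypersurface of an $(m+1)$-plane and for every convex domain of an $m$-plane. Collapsing these examples to an $(m-1)$-dimensional convex set shows that both coefficients are also optimal for maps to $\R^{m-1}$. The theorem is thus a comparison principle: a closed $m$-dimensional submanifold that admits a $1$-Lipschitz map onto a closed convex hypersurface of $\R^{m+1}$ has at least as much total mean curvature as that hypersurface.

Earlier estimates in higher dimensions bound other quantities. Topping \cite{Topping2008} controlled the intrinsic diameter by $\int|\mathbf H_f|^{m-1}$. Brendle's inequality \cite{Brendle} controls the volume of $\Sigma$, and its extremals are flat balls. Agostiniani--Fogagnolo--Mazzieri \cite{AFM} obtained a sharp bound for the perimeter of the outward minimizing hull of a domain. In $\R^3$, Minkowski's area inequality has just been extended to all embedded surfaces \cite{FM,LL1}, with Topping's theorem as a key ingredient in \cite{FM}.

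The proof of \eqref{eq:TM} combines Crofton's formula with the fact that plane sections of the mean-convex hull have no holes. As Fogagnolo--Mazzieri explain in \cite[Section~1]{FM}, this mechanism is specific to $\R^3$. There is a second obstacle. For connected surfaces, \eqref{eq:TM} is really an estimate for the convex hull. For $m\geq3$ no such estimate holds, because a thin tube around any closed curve has arbitrarily small total mean curvature.

Our method also applies to curvatures of higher order. As in \cite{Miura2026}, an \emph{immersed solid} is an immersion $F:\Omega\to\R^n$ of a compact $n$-manifold with boundary. Let $A$ be the shape operator of its boundary for the outward normal $\nu$, so that $A=I$ for the unit ball. Let $\sigma_j(A)$ be the $j$th elementary symmetric function of its eigenvalues, and let $\Gamma_j\coloneqq\{\sigma_1>0,\ldots,\sigma_j>0\}$. Define $\sigma_j^+\coloneqq\sigma_j$ on $\Gamma_j$ and $\sigma_j^+\coloneqq0$ elsewhere, with $\sigma_0^+\coloneqq1$.

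\begin{theorem}\label{thm:solid}
Let $F:\Omega\to\R^n$ be an immersed solid and $0\leq j\leq n-2$. Then every $1$-Lipschitz map $\phi:F(\Omega)\to\R^{n'}$ satisfies
\[
\V_{n-1-j}\bigl(\phi(F(\Omega))\bigr)\leq\frac1{|\Sph^j|}\int_{\partial\Omega}\sigma_j^+(A)\,d\mu .
\]
\end{theorem}

Equality holds for $\phi=\mathrm{id}$ on every smooth convex body. The case $n=3$, $j=1$, $\phi=\mathrm{id}$ is \cite[Theorem~2.1]{Miura2026}. For embedded spheres with $A\in\Gamma_{n-2}$, a comparison with the convex hull corresponding to $j=n-2$, $\phi=\mathrm{id}$ is due to Li--Li \cite{LL2}.

We single out two consequences.

\begin{corollary}\label{cor:minimal}
Let $f:\Sigma\to\R^n$ be a minimal immersion of a compact $m$-manifold, $m\geq2$. Then
\[
\Vol(\partial\Sigma)\geq2\,\HH^{m-1}\bigl(\phi(f(\Sigma))\bigr)
\]
for every $1$-Lipschitz map $\phi:f(\Sigma)\to\R^{m-1}$.
\end{corollary}

This is Theorem~\ref{thm:main} with $\mathbf H_f=0$. It is the $m$-dimensional form of the length--diameter inequality conjectured by Miura \cite{Miura2022}.

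\begin{corollary}\label{cor:convex}
Let $K$ be a compact convex set and $\phi:K\to\R^{n'}$ a $1$-Lipschitz map. Then $\V_d(\phi(K))\leq V_d(K)$ for all $d\geq1$. In particular, if $\phi(K)$ is convex, then $V_d(\phi(K))\leq V_d(K)$.
\end{corollary}

\begin{proof}
Regard $K$ as a subset of $\R^n$ with $n>d$, and extend $\phi$ by Kirszbraun's theorem. Apply Theorem~\ref{thm:solid} to smooth convex bodies decreasing to $K$.
\end{proof}

For $d=1$ this is the classical theorem of Sudakov \cite{Sudakov} and Alexander \cite{Alexander}. For linear $\phi$ see Paouris--Pivovarov \cite{PP}. Mourtada \cite{Mourtada} proved monotonicity under nonlinear contractions for the Wills functional, which equals $\sum_dV_d$ on convex sets. We know of no earlier proof for the individual intermediate volumes.

The proofs study the least value $q(K)$ of $\int\sigma_k^+$ among solids containing a set $K$. We never construct a minimizer, and so need no regularity theory for hulls. Instead we add one dimension and enclose a long cone over $K$ by a smooth hypersurface with prescribed $\sigma_{k+1}$. This gains one order of convexity at asymptotically no cost. Fully nonlinear equations were brought to bear on nonconvex quermassintegrals by Trudinger \cite{Trudinger}. The only existence theorem we use is that of Caffarelli--Nirenberg--Spruck \cite{CNS4}.

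The extra convexity makes the Newton tensor $T_k$ nonnegative, and we use this twice. First, transporting the prescribed curvature as a density shows that $q$ does not increase along contracting flows. Second, hyperplane sections are again efficient competitors. Alternately adding a dimension and slicing, we trade the dimensions of $K$ for flat ones until $K$ is a point. An inequality of Chang--Wang \cite{CW} and Qiu \cite{Qiu} settles that case. Submanifolds are then reduced to solids by a version of Miura's doubling \cite{Miura2022,Miura2026}.

We do not classify the equality cases. Since projections ignore multiplicity, our results also leave open Minkowski's area inequality in $\R^n$, $n\geq4$.

Section~\ref{sec:enclosure} constructs the enclosures. Sections~\ref{sec:contraction} and~\ref{sec:projection} contain the two estimates for $q$, and Section~\ref{sec:tubes} deduces the theorems.

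\section{Star-shaped enclosures}\label{sec:enclosure}

We use the following standard facts \cite{CNS3,Reilly}. The set $\Gamma_j$ is an open convex cone of symmetric matrices. Since $\sigma_j=0$ on its boundary, $\sigma_j^+$ is continuous. Adding a positive semidefinite matrix preserves $\Gamma_j$ and does not decrease $\sigma_j$ there. The restriction of a form in $\Gamma_{j+1}$ to a hyperplane lies in $\Gamma_j$. The Newton tensors $T_0=I$, $T_j=\sigma_jI-AT_{j-1}$ satisfy $T_j(\eta,\eta)=\sigma_j(A|_{\eta^\perp})$ for unit $\eta$. Hence $T_j\geq0$ on $\overline\Gamma_{j+1}$.

On a closed hypersurface of dimension $p$ we have $\dive T_j=0$, $\tr T_j=(p-j)\sigma_j$ and $\tr(T_jA)=(j+1)\sigma_{j+1}$. Therefore, for an ambient vector field $Y$,
\begin{equation}\label{eq:stress}
(j+1)\int\sigma_{j+1}\langle Y,\nu\rangle\,d\mu=\int\sum_{a,b}T_j(e_a,e_b)\langle D_{e_a}Y,e_b\rangle\,d\mu,
\end{equation}
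where $(e_a)$ is an orthonormal tangent frame. The left-hand side is the first variation of $\int\sigma_j\,d\mu$. The position vector $X$ gives Minkowski's formula
\begin{equation}\label{eq:minkowski}
(j+1)\int\sigma_{j+1}\langle X,\nu\rangle\,d\mu=(p-j)\int\sigma_j\,d\mu.
\end{equation}

A \emph{domain} is an embedded solid, so it is compact and may be disconnected. It is \emph{$j$-convex} if $A\in\overline\Gamma_j$ everywhere, and \emph{strictly $j$-convex} if $A\in\Gamma_j$. It is \emph{star-shaped} if its boundary is a smooth radial graph over the unit sphere.

Until Section~\ref{sec:tubes}, fix integers $k,d\geq1$ and put $N\coloneqq k+d+1$. For a solid in any dimension write $\M(\Omega)\coloneqq\int_{\partial\Omega}\sigma_k^+\,d\mu$. For compact $K\subset\R^N$, set
\[
q(K)\coloneqq\inf\{\M(\Omega): F:\Omega\to\R^N\text{ is an immersed solid and }K\subset F(\inte\Omega)\}.
\]
Then $q$ is monotone and $q(tK)=t^dq(K)$. Since $F(\inte\Omega)$ is open, the values of $q$ on shrinking neighborhoods of $K$ tend to $q(K)$. Points of $\R^{N+1}$ are written $X=(x,z)\in\R^N\times\R$.

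We begin with sections. For $|c|<1$, define
\[
h(c)\coloneqq\int_0^c(1-y^2)^{-(k+1)/2}\,dy,\qquad g(c)\coloneqq(1-c^2)h'(c)-kc\,h(c),
\]
and put $g(\pm1)\coloneqq-\infty$. The function $g$ is even, $g(0)=1$, and $g'=-ch'-kh$. Thus $g$ decreases in $|c|$ and
\begin{equation}\label{eq:g}
g(c)\leq1-c^2.
\end{equation}

\begin{lemma}\label{lem:slice}
Let $D$ be a $(k+1)$-convex domain in a Euclidean space of dimension at least $k+2$, and let $e$ be a unit vector. For almost every $t$, the section $D^t\coloneqq D\cap\{\langle X,e\rangle=t\}$ is a $k$-convex domain of its hyperplane, and
\[
\int_\R\M(D^t)\,dt\leq\int_{\partial D}g(\langle\nu,e\rangle)\,\sigma_k\,d\mu\leq\M(D).
\]
For a round ball, the first inequality is an equality.
\end{lemma}

\begin{proof}
On $\partial D$ put $z=\langle X,e\rangle$, $c=\langle\nu,e\rangle$ and $s=|\nabla z|=\sqrt{1-c^2}$. At a regular value $t$, the second fundamental form of $\partial D^t$ is $s^{-1}A|_{(\nabla z)^\perp}\in\overline\Gamma_k$. By the coarea formula,
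\begin{equation}\label{eq:coarea}
\int_\R\M(D^t)\,dt=\int_{\{s>0\}}s^{-k-1}T_k(\nabla z,\nabla z)\,d\mu.
\end{equation}
For $\Lambda\geq1$ define $h_\Lambda\in C^1([-1,1])$ by $h_\Lambda(0)=0$ and $h_\Lambda'=\min\{h',\Lambda\}$. Put $g_\Lambda=(1-c^2)h_\Lambda'-kch_\Lambda$. Since $\nabla^2z=-cA$ and $\nabla c=A\nabla z$,
\[
\dive\bigl(h_\Lambda(c)T_{k-1}\nabla z\bigr)=g_\Lambda(c)\sigma_k-h_\Lambda'(c)T_k(\nabla z,\nabla z).
\]
As $T_k\geq0$, it follows that $\int g_\Lambda(c)\sigma_k\,d\mu$ increases to \eqref{eq:coarea} as $\Lambda\to\infty$. The function $g_\Lambda$ equals $g$ where $h'\leq\Lambda$ and decreases in $|c|$ elsewhere. So $g_\Lambda\leq1$, and $g_\Lambda\to g$ on $[-1,1]$. Fatou's lemma for $1-g_\Lambda$ proves the first inequality, and \eqref{eq:g} proves the second. Finally, $|g_\Lambda|\leq Cs^{-k}$, which is integrable on a round sphere of dimension at least $k+1$. Dominated convergence gives equality there.
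\end{proof}

The existence theorem we need is the following.

\begin{theorem}[Caffarelli--Nirenberg--Spruck \cite{CNS4}]\label{thm:CNS}
Let $1\leq j\leq N$, and let $\psi$ be smooth and positive on a shell $\{r_1\leq|X|\leq r_2\}\subset\R^{N+1}$. Suppose that $|X|^j\psi(X)$ is nonincreasing along rays, is at least $\binom Nj$ for $|X|=r_1$, and is at most $\binom Nj$ for $|X|=r_2$. Then there is a strictly $j$-convex star-shaped domain whose boundary lies in the shell and satisfies $\sigma_j(A)=\psi(X)$.
\end{theorem}

\begin{lemma}\label{lem:cone}
Let $F:\Omega\to\R^N$ be an immersed solid. There is a constant $C$ such that, for all large $L$, some strictly $(k+1)$-convex star-shaped domain $D\subset\R^{N+1}$ satisfies
\[
F(\Omega)\times\{L\}\subset\inte D,\qquad D\subset\{|x|\leq C\},\qquad \M(D)\leq\frac L{d+1}\M(\Omega)+C.
\]
\end{lemma}

Being star-shaped, $D$ contains the whole cone over $F(\Omega)\times\{L\}$ in its interior.

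\begin{proof}
Constants $C$ below do not depend on $L$.

\emph{Step 1: The prescribed curvature.}
For small $\delta>0$, let $Z$ be the closed $\delta$-neighborhood of $F(\Omega)\times\{L\}$ in $\R^{N+1}$. It contains the immersed half-tube
\[
\Psi(p,\theta)\coloneqq(F(p),L)+\delta\mathbf n,\qquad \mathbf n\coloneqq(\sin\theta\,\nu(p),\cos\theta),\qquad(p,\theta)\in\partial\Omega\times[0,\pi].
\]
If $\kappa_i$ are the principal curvatures of $\partial\Omega$, those of $\Psi$ for the normal $\mathbf n$ are $1/\delta$ and $\kappa_i\sin\theta/(1+\delta\kappa_i\sin\theta)$. When $A_\Psi\in\Gamma_{k+1}$, the latter form a vector in $\Gamma_k$. Hence, uniformly as $\delta\to0$,
\[
\sigma_{k+1}^+(A_\Psi)\,d\mu_\Psi\leq\bigl(\sin^k\theta\,\sigma_k^+(\kappa)+o(1)\bigr)\,d\theta\,d\mu .
\]
Also $\langle\Psi,\mathbf n\rangle_+\leq L(\cos\theta)_++C$. We may therefore fix $\delta=\delta(L)<1$ so that
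\begin{equation}\label{eq:source}
\int\sigma_{k+1}^+(A_\Psi)\langle\Psi,\mathbf n\rangle_+\,d\mu_\Psi\leq\frac L{k+1}\M(\Omega)+C.
\end{equation}

For $\omega\in\Sph^N$, let $b_*(\omega)$ be the maximum of $|\Psi|^{N+1}\sigma_{k+1}^+(A_\Psi)$ over the points with $\Psi/|\Psi|=\omega$ and $\langle\Psi,\mathbf n\rangle\geq0$. Put $b_*(\omega)=0$ if there are none. This function is bounded and upper semicontinuous, and it vanishes outside a cap of radius $C/L$ about $(0,1)$. The Jacobian of $\Psi/|\Psi|$ is $|\langle\Psi,\mathbf n\rangle||\Psi|^{-N-1}$. By the area formula, $\int_{\Sph^N}b_*$ is at most the left-hand side of \eqref{eq:source}. Choose a smooth $b\geq b_*$, supported in a cap of radius $2C/L$, with $\int b\leq\int b_*+1$.

\emph{Step 2: The domain and its bounds.}
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,2L]$ and $\zeta=0$ on $[3L,\infty)$. Put $c_0=\binom N{k+1}$ and
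\[
\psi(X)\coloneqq|X|^{-N-1}\bigl(c_0+\zeta(|X|)\,b(X/|X|)\bigr).
\]
Theorem~\ref{thm:CNS}, with $r_1=1/2$ and $r_2=3L$, gives a domain $D$ with $\sigma_{k+1}=\psi$. By \eqref{eq:minkowski} and radial projection,
\[
(d+1)\M(D)=(k+1)\int_{\partial D}\psi\,\langle X,\nu\rangle\,d\mu\leq(k+1)\int_{\Sph^N}(c_0+b)\leq L\M(\Omega)+C.
\]
Let $R$ be the maximum of $|x|$ on $D$. At a maximum point, comparison with a round cylinder gives $\psi\geq\binom{N-1}{k+1}R^{-k-1}$. The coefficient is positive because $d\geq1$. If the point lies in the support of $\zeta b$, then $R\leq C$. Otherwise $\psi\leq c_0R^{-N-1}$ there, and again $R\leq C$.

\emph{Step 3: Enclosure.}
Let $\lambda$ be the least number with $Z\subset\lambda D$. We must show that $\lambda<1$. Take $X\in Z\cap\partial(\lambda D)$, and let $\xi=(\xi',\xi_z)$ be the outward normal of $\lambda D$ there. The point $X$ lies in a ball of radius $\delta$ that is contained in $Z$ and centered at some $(F(p),L)$. Hence $X=(F(p),L)+\delta\xi$.

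The horizontal set $(F(\Omega)\times\{L\})+\delta\xi$ lies in $\lambda D$ and contains $X$. If $\xi'=0$, it contains segments issuing from $X$ in an open half-space of tangent directions. Then $A_{\lambda D}\leq0$ at $X$, contrary to $\sigma_1>0$. So $\xi'\neq0$. The same inclusion now forces $p\in\partial\Omega$ and $\xi'=|\xi'|\nu(p)$.

Thus $X=\Psi(p,\theta)$ with $0<\theta<\pi$ and $\mathbf n=\xi$. We have $\langle X,\mathbf n\rangle>0$ and $A_\Psi\geq A_{\lambda D}\in\Gamma_{k+1}$. If $\lambda\geq1$, then with $\omega=X/|X|$,
\[
b_*(\omega)\geq|X|^{N+1}\sigma_{k+1}^+(A_\Psi)\geq|X|^{N+1}\lambda^{-k-1}\psi(X/\lambda)=\lambda^{N-k}(c_0+b(\omega))>b_*(\omega),
\]
which is absurd.
\end{proof}

\section{A contraction estimate}\label{sec:contraction}

A nonlinear map can destroy the convexity of an enclosing domain. We therefore transport its curvature, and solve for a new domain at each time.

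\begin{proposition}\label{prop:contraction}
Let $Y_t$, $0\leq t\leq1$, be a smooth family of vector fields on $\R^N$ such that $DY_t$ and $Y_t(x)-DY_t(x)x$ are uniformly bounded. Assume that $\langle DY_t\,\xi,\xi\rangle\leq0$ for all $\xi$. Then the time-one map $\Phi$ satisfies $q(\Phi(K))\leq q(K)$ for every compact $K\subset\R^N$.
\end{proposition}

\begin{proof}
Take an immersed solid with $K\subset F(\inte\Omega)$. For large $L$, let $D_0$ be the domain from Lemma~\ref{lem:cone}.

\emph{Step 1: A homogeneous flow.}
On $\R^{N+1}\setminus\{0\}$ put
\[
\widehat Y_t(X)\coloneqq\bigl(\varsigma\,Y_t(x/\varsigma),\,0\bigr),\qquad\varsigma\coloneqq|X|/L.
\]
This field is homogeneous of degree one, so its flow $\widehat\Phi_t$ commutes with dilations. Since $|D\varsigma|=1/L$, the assumptions give
\begin{equation}\label{eq:almost}
\langle D\widehat Y_t\,\xi,\xi\rangle\leq CL^{-1}|\xi|^2,
\end{equation}
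with $C$ independent of $L$. The flow preserves the hyperplane $\{z=L\}$, on which $\widehat Y_t\to Y_t$ locally uniformly as $L\to\infty$. As $F(\inte\Omega)$ is a neighborhood of $K$, for large $L$ we obtain
\begin{equation}\label{eq:covered}
\Phi(K)\times\{L\}\subset\inte\widehat\Phi_1(D_0).
\end{equation}
Fix such an $L$.

\emph{Step 2: Transport of the curvature.}
Let $u_0>0$ be the function, homogeneous of degree one, that equals $1$ on $\partial D_0$. Let $b_0>0$ be the function, homogeneous of degree zero, that equals $\sigma_{k+1}$ on $\partial D_0$. For a large exponent $P>N+1$, set
\[
u_t\coloneqq u_0\circ\widehat\Phi_t^{-1},\qquad b_t\coloneqq(b_0\circ\widehat\Phi_t^{-1})\det D\widehat\Phi_t^{-1},\qquad\psi_t\coloneqq b_tu_t^{-P}.
\]
Then $\psi_t$ is homogeneous of degree $-P$, and
\begin{equation}\label{eq:continuity}
\partial_t\psi_t+\dive(\psi_t\widehat Y_t)=0.
\end{equation}
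Theorem~\ref{thm:CNS}, applied in a wide shell, gives a strictly $(k+1)$-convex star-shaped domain $D_t$ with $\sigma_{k+1}=\psi_t$.

This domain is unique. Indeed, let $D'$ be any star-shaped domain, and let $\lambda$ be least with $D'\subset\lambda D_t$. At a common boundary point $X$,
\begin{equation}\label{eq:touch}
\sigma_{k+1}(A_{D'})(X)\geq\lambda^{-k-1}\psi_t(X/\lambda)=\lambda^{P-k-1}\psi_t(X).
\end{equation}
If $D'$ is a second solution, this gives $\lambda\leq1$, and we may exchange the two. In particular, the solution at $t=0$ is the original $D_0$.

The family $D_t$ is smooth in $t$. To see this, write $\partial D_t=\{e^{w(\omega)}\omega\}$. By scaling, the equation takes the form
\[
\mathcal G(\nabla^2w,\nabla w)+(P-k-1)w=\log\psi_t(\omega)\qquad\text{on }\Sph^N.
\]
Its linearization is $-a^{ij}\nabla_{ij}+\beta^i\nabla_i+(P-k-1)$, where $(a^{ij})>0$ because $T_k>0$. This operator is invertible from $C^{2,\alpha}$ to $C^\alpha$. The implicit function theorem, elliptic regularity and uniqueness prove the claim.

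\emph{Step 3: Monotonicity.}
Consider
\[
J(t)\coloneqq\M(D_t)+(k+1)\int_{\R^{N+1}\setminus D_t}\psi_t\,dX.
\]
If $v$ is the normal speed of $\partial D_t$, the motion of the boundary contributes $(k+1)\int(\sigma_{k+1}-\psi_t)v\,d\mu=0$ to $J'$. For the remaining term we use \eqref{eq:continuity}. There is no flux at infinity since $P>N+1$. Thus
\[
J'(t)=(k+1)\int_{\partial D_t}\sigma_{k+1}\langle\widehat Y_t,\nu\rangle\,d\mu\leq\frac CL\int_{\partial D_t}\tr T_k\,d\mu\leq\frac{C(d+1)}LJ(t),
\]
by \eqref{eq:stress}, \eqref{eq:almost} and $T_k\geq0$. Consequently $\M(D_1)\leq e^{C(d+1)/L}J(0)$.

\emph{Step 4: Passage to the limit.}
Let $P\to\infty$. Since $u_0>1$ outside $D_0$, we have $J(0)\to\M(D_0)$. Apply \eqref{eq:touch} at $t=1$ to $D'=\widehat\Phi_1(D_0)=\{u_1\leq1\}$. On its boundary $\psi_1=b_1$, and neither $D'$ nor $b_1$ depends on $P$. Hence $\limsup_{P\to\infty}\lambda\leq1$. For large $P$, the domain $D\coloneqq\lambda D_1$ therefore contains $\widehat\Phi_1(D_0)$ and satisfies
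\[
\M(D)\leq e^{C(d+1)/L}\M(D_0)+1\leq\frac L{d+1}\M(\Omega)+O(1).
\]
By \eqref{eq:covered}, its section at height $z\in(0,L)$ contains $(z/L)\Phi(K)$ in its interior. Lemma~\ref{lem:slice} gives
\[
\M(D)\geq\int_0^L(z/L)^d\,q(\Phi(K))\,dz=\frac L{d+1}\,q(\Phi(K)).
\]
Let $L\to\infty$ and take the infimum over the solid.
\end{proof}

\section{A projection estimate}\label{sec:projection}

This section is devoted to the sharp lower bound for $q$.

\begin{proposition}\label{prop:projection}
Every compact set $K\subset\R^N$ satisfies $q(K)\geq|\Sph^k|\,\V_d(K)$.
\end{proposition}

The proof needs three lemmas. The first is essentially the boundary estimate of Chang--Wang \cite{CW} and Qiu \cite{Qiu}. We include a proof of the form that we use.

\begin{lemma}\label{lem:hessian}
Let $D\subset\R^{N+1}$ be a $(k+1)$-convex domain. Let $w$ be a smooth convex function on $\R^{N+1}$ with $|Dw|<1$. Then
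\[
(k+1)\int_D\sigma_{k+1}(D^2w)\,dX\leq\M(D).
\]
\end{lemma}

\begin{proof}
For $Y:\partial D\to\R^{N+1}$, the signed volume enclosed by the map $X+rY$ is a polynomial in $r$. Let $\mathcal I(Y)$ be its coefficient of $r^{k+1}$. Then $\mathcal I(Dw)=\int_D\sigma_{k+1}(D^2w)$, and Steiner's formula gives $\mathcal I(\nu)=\M(D)/(k+1)$. Along a path of fields, the derivative of $\mathcal I$ is the coefficient of $r^k$ in
\begin{equation}\label{eq:det}
\int_{\partial D}\det(\dot Y,\,e_1+rD_{e_1}Y,\ldots,e_N+rD_{e_N}Y)\,d\mu,
\end{equation}
where $(\nu,e_1,\ldots,e_N)$ is a positive orthonormal frame. We join $Dw$ to $\nu$ by a path along which this coefficient is nonnegative.

Take $Y=t\nabla w+\tau\nu$, where $\nabla$ is the tangential gradient. Then
\[
B\coloneqq\bigl(\langle D_{e_a}Y,e_b\rangle\bigr)=t\,D^2w|_{T\partial D}+(\tau-t\,\partial_\nu w)A,
\]
which lies in $\overline\Gamma_{k+1}$ whenever $t\geq0$ and $\tau\geq t\,\partial_\nu w$.

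First keep $t=1$ and raise $\tau$ linearly from $\partial_\nu w$ to $\sqrt{1-|\nabla w|^2}$. The coefficient of $r^k$ in the integrand of \eqref{eq:det} is $\dot\tau\,\sigma_k(B)\geq0$.

Next lower $t$ from $1$ to $0$, with $\tau=\sqrt{1-t^2|\nabla w|^2}\geq t\,\partial_\nu w$. Where $\nabla w=0$ we have $\dot Y=0$. Elsewhere take $e_1=\nabla w/|\nabla w|$ and write $Y=\cos\theta\,\nu+\sin\theta\,e_1$, so that $\sin\theta\geq0$ and $\dot\theta\leq0$. Expand the determinant in the positive frame $(Y,\partial_\theta Y,e_2,\ldots,e_N)$. Since $|Y|=1$, it equals $-\dot\theta\sin\theta\det(I+rB|_{e_1^\perp})$. Its coefficient of $r^k$ is $-\dot\theta\sin\theta\,\sigma_k(B|_{e_1^\perp})\geq0$.
\end{proof}

The other two lemmas turn the cone of Lemma~\ref{lem:cone} into a cylinder.

\begin{lemma}\label{lem:cut}
Let $D\subset\R^{N+1}$ be a strictly $(k+1)$-convex domain, and let $t$ be a regular value of $z|_{\partial D}$. Put $E\coloneqq\partial D\cap\{z=t\}$, with shape operator $A_E$ in its hyperplane. There are $(k+1)$-convex domains $D_\pm\supset D\cap\{\pm(z-t)\geq1\}$ such that
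\[
\M(D_+)+\M(D_-)\leq\M(D)+2\pi\int_E\sigma_{k-1}(A_E)\,d\mu+1.
\]
\end{lemma}

\begin{proof}
We round the edge of $D\cap\{z\geq t\}$. Let $\varrho$ be the signed distance to $\partial D$, negative inside, and put $u=\varrho+\Lambda\varrho^2$ and $v=t-z$. On $\partial D$ we have $D^2u=A\oplus2\Lambda$. Fix $\Lambda$ so large that $D^2u\in\Gamma_{k+2}$ near $\partial D$. A neighborhood of $E$ is a product of $E$ with a small square having coordinates $(u,v)$. In it, replace the quadrant $\{u,v\leq0\}$ by $\delta S$, where $S$ is a fixed smooth convex region obtained by rounding its corner.

Let $(\alpha,\beta)$, $\kappa$ and $l$ be the outward normal, curvature and arclength of $\partial S$, so that $\alpha,\beta,\kappa\geq0$. Put $Y=\alpha Du+\beta Dv$, and let $\vartheta$ be the tangential part of $-\beta Du+\alpha Dv$. The second fundamental form of the rounded zone is the restriction to its tangent space of
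\[
|Y|^{-1}\bigl(\alpha D^2u+\delta^{-1}\kappa\,\vartheta\otimes\vartheta\bigr).
\]
This restriction lies in $\overline\Gamma_{k+1}$. The rest of the new boundary is flat or part of $\partial D$. So the resulting domain $D_+$ is $(k+1)$-convex.

As $\delta\to0$, the area element of the zone is $(1+o(1))\,\delta|\vartheta|^{-1}dl\,d\mu_E$, and the tangential complement of $\vartheta$ tends to $TE$. The integral of $\sigma_k$ over the zone thus tends to
\[
\int_E\int\sigma_{k-1}\bigl(\alpha|Y|^{-1}D^2u|_{TE}\bigr)\,\frac{\kappa|\vartheta|}{|Y|}\,dl\,d\mu_E.
\]
Here $\kappa|\vartheta||Y|^{-1}dl$ is the turning of $Y/|Y|$ in the normal plane of $E$, and its total is less than $\pi$. Moreover $D^2u|_{TE}=sA_E$, where $s$ is the length of the horizontal part of $Du$, and $\alpha s\leq|Y|$. The limit is therefore at most $\pi\int_E\sigma_{k-1}(A_E)$. Construct $D_-$ in the same way and take $\delta$ small.
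\end{proof}

\begin{lemma}\label{lem:cylinder}
Let $K\subset\R^N$ be nonempty and compact, and let $\eps>0$. There are a compact interval $I$ of positive length and a $(k+1)$-convex domain $D\subset\R^{N+1}$ with
\[
K\times I\subset\inte D,\qquad\M(D)\leq|I|\,(q(K)+3\eps).
\]
\end{lemma}

\begin{proof}
Choose $\tau\in(0,1)$ so that $K'\coloneqq\bigcup_{\tau\leq t\leq1}t^{-1}K$ satisfies $b\coloneqq q(K')\leq q(K)+\eps$. Then choose a solid with $K'\subset F(\inte\Omega)$ and $\M(\Omega)\leq b+(1-\tau)\eps$. Let $D_0$ be given by Lemma~\ref{lem:cone}.

By Lemma~\ref{lem:slice}, some regular height $t\in[\tau L,\tau L+\sqrt L]$ has $\M(D_0^t)=O(\sqrt L)$. This section is $k$-convex and lies in a fixed ball. Hence \eqref{eq:minkowski} gives $\int_{\partial D_0^t}\sigma_{k-1}=O(\sqrt L)$. Cut $D_0$ at this height by Lemma~\ref{lem:cut}. Applying Lemma~\ref{lem:slice} to the lower piece yields
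\[
\M(D_-)\geq\int_0^{\tau L-1}(z/L)^d\,b\,dz=\frac{L\tau^{d+1}}{d+1}\,b-O(1).
\]
It follows that
\[
\M(D_+)\leq\frac L{d+1}\bigl(\M(\Omega)-\tau^{d+1}b\bigr)+O(\sqrt L)\leq(1-\tau)L(b+\eps)+O(\sqrt L).
\]
By the definition of $K'$, the interior of $D_+$ contains $K\times[\tau L+\sqrt L+2,L]$. Take $D=D_+$ with $L$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:projection}]
We prove by induction on $p=k+1,\ldots,N$ that
\begin{equation}\label{eq:induction}
q(K\times Q)\geq|\Sph^k|\,\V_{p-1-k}(K)\,|Q|
\end{equation}
for every compact $K\subset\R^p$ and every nondegenerate closed box $Q\subset\R^{N-p}$. A box in $\R^0$ has volume one, so the case $p=N$ is the proposition. We may assume that $K\neq\varnothing$.

\emph{Step 1: The case $p=k+1$.}
Here $\V_0(K)=1$, and we may suppose that $0\in K$. Apply Lemma~\ref{lem:cylinder} to $K\times Q$. The resulting domain contains $B_r\times Q\times I$ for some small ball $B_r\subset\R^{k+1}$ about $0$. Use Lemma~\ref{lem:hessian} with $w=\sqrt{|x'|^2+\delta^2}$, where $x'$ denotes the first $k+1$ coordinates. Then $\sigma_{k+1}(D^2w)=\det D^2_{x'}w\geq0$, and its integral over $B_r$ tends to $\omega_{k+1}$ as $\delta\to0$. So $\M(D)\geq|\Sph^k||Q||I|$, and \eqref{eq:induction} follows as $\eps\to0$.

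\emph{Step 2: Almost minimizers have horizontal normals.}
Let $p\geq k+2$ and put $b\coloneqq\inf_Qq(K\times Q)/|Q|$. Lemma~\ref{lem:cylinder} gives boxes $Q_i\subset\R^{N+1-p}$ and $(k+1)$-convex domains $D_i\subset\R^{N+1}$ with
\[
K\times Q_i\subset\inte D_i,\qquad\limsup_{i\to\infty}\M(D_i)/|Q_i|\leq b.
\]
Let $\mu_i$ be the image of the measure $|Q_i|^{-1}\sigma_k\,d\mu$ under the Gauss map $\partial D_i\to\Sph^N$. After passing to a subsequence, $\mu_i$ converges weakly to a measure $\mu_\infty$ of mass at most $b$.

Slice $D_i$ orthogonally to an edge direction $e$ of $Q_i$. Each section meeting $K\times Q_i$ contains a copy of $K\times Q_i'$ in its interior, where $Q_i'\subset\R^{N-p}$ is the corresponding facet of $Q_i$. By the definition of $b$, Lemma~\ref{lem:slice} and \eqref{eq:g},
\[
b\leq\int_{\Sph^N}\bigl(1-\langle\nu,e\rangle^2\bigr)\,d\mu_i(\nu).
\]
This holds for all $N+1-p$ edge directions. Hence $\mu_\infty$ has mass $b$ and is concentrated on $\Sph^{p-1}\times\{0\}$.

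\emph{Step 3: Averaging over sections of $K$.}
Put $j=p-1-k\geq1$. For $e\in\Sph^{p-1}$ let $P_{e,t}=\{x\in\R^p:\langle x,e\rangle=t\}$, and let $de$ be the invariant probability measure on $\Sph^{p-1}$. For a $(j-1)$-plane $E\subset e^\perp$, Fubini's theorem gives
\[
\int_\R\HH^{j-1}\bigl(\pi_E(K\cap P_{e,t})\bigr)\,dt=\HH^j(\pi_{E\oplus\R e}K).
\]
Averaging over $E$ and $e$, we find a constant $\gamma=\gamma(p,k)>0$ such that
\begin{equation}\label{eq:crofton}
\int_{\Sph^{p-1}}\int_\R\V_{j-1}(K\cap P_{e,t})\,dt\,de=\gamma\,\V_j(K)
\end{equation}
for all compact $K\subset\R^p$.

Define $G(\rho)\coloneqq\int_{\Sph^{p-1}}g(\rho e_1)\,de$ for $0\leq\rho\leq1$. Apply \eqref{eq:crofton} and the equality case of Lemma~\ref{lem:slice} to the unit ball of $\R^p$. We have $\M=|\Sph^k|V_j$ for this ball and $\M=|\Sph^k|V_{j-1}$ for its sections, so $G(1)=\gamma$. Since $g(e_1)\leq g(\rho e_1)\leq1$, the function $G$ is continuous on $[0,1]$.

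Now slice $D_i$ by the hyperplanes $P_{e,t}\times\R^{N+1-p}$. Each section contains $(K\cap P_{e,t})\times Q_i$ in its interior. The induction hypothesis and Lemma~\ref{lem:slice} give
\[
|\Sph^k|\int_\R\V_{j-1}(K\cap P_{e,t})\,dt\leq\int_{\Sph^N}g(\langle\nu,e\rangle)\,d\mu_i(\nu).
\]
Average over $e$, which is legitimate because $g\leq1$. Writing $\nu'$ for the component of $\nu$ in $\R^p$, we conclude from Step~2 that
\[
\gamma\,|\Sph^k|\,\V_j(K)\leq\int_{\Sph^N}G(|\nu'|)\,d\mu_i\longrightarrow G(1)\,b=\gamma b.
\]
This proves \eqref{eq:induction}.
\end{proof}

\section{Lipschitz maps and tubes}\label{sec:tubes}

To compare different ambient dimensions we use the Gaussian form of Kubota's formula. If $G$ is a $d\times n$ matrix with independent standard normal entries, then
\begin{equation}\label{eq:gauss}
\V_d(K)=\frac{(2\pi)^{d/2}}{d!\,\omega_d}\,\mathbf E\,\HH^d(GK)\qquad(K\subset\R^n\text{ compact}).
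\end{equation}
Indeed, $\HH^d(GK)=\det(GG^{\mathsf T})^{1/2}\HH^d(\pi_EK)$, where the row space $E$ is uniformly distributed and independent of the determinant. The constant is the one in Tsirelson's formula for convex sets \cite{Tsirelson}. In particular, $\V_d$ is unchanged by adding ambient dimensions, so in both theorems we may assume that $n'$ is large.

We now combine the two preceding sections. A $1$-Lipschitz map can be reached by a continuous contraction in a larger space; this is the well-known leapfrog device, see \cite{Alexander}. We need a version that consists of ambient diffeomorphisms.

\begin{proposition}\label{prop:lipschitz}
Let $N=n+n'=k+d+1$ with $k,d\geq1$ and $n'\geq d$. Let $K\subset\R^n$ be compact and $\phi:K\to\R^{n'}$ be $1$-Lipschitz. Then $|\Sph^k|\,\V_d(\phi(K))\leq q(K\times\{0\})$.
\end{proposition}

\begin{proof}
Take an immersed solid in $\R^N$ with $K\times\{0\}\subset F(\inte\Omega)$. Set $\phi=0$ outside a large ball and extend it by Kirszbraun's theorem. Given a small $t_0>0$, mollification yields a smooth compactly supported $1$-Lipschitz map $\varphi$ with $|\varphi-\phi|\leq t_0^2/2$. For $0<t<\pi/2$, define diffeomorphisms of $\R^n\times\R^{n'}$ by
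\[
\Phi_t(x,y)\coloneqq\Bigl(\cos t\;x,\ \sin t\;\varphi(x)+\frac y{\sin t}\Bigr).
\]
Their velocity field is
\[
Y_t(u,v)=\bigl(-\tan t\;u,\ 2\cos t\;\varphi(u/\cos t)-\cot t\;v\bigr).
\]
For $\xi=(\xi_1,\xi_2)$ it satisfies
\[
\langle DY_t\,\xi,\xi\rangle\leq-\tan t\,|\xi_1|^2+2|\xi_1||\xi_2|-\cot t\,|\xi_2|^2\leq0.
\]
The boundedness assumptions of Proposition~\ref{prop:contraction} hold on compact time intervals.

Put $K'=K\times\{|y|\leq t_0^2\}$. If $t_0$ is small, then $\Phi_{t_0}(K')\subset F(\inte\Omega)$. Propositions~\ref{prop:projection} and~\ref{prop:contraction} now give
\[
|\Sph^k|\,\V_d(\Phi_t(K'))\leq q(\Phi_t(K'))\leq q(\Phi_{t_0}(K'))\leq\M(\Omega)\qquad(t_0\leq t<\pi/2).
\]

Write a Gaussian $d\times N$ matrix as $G=(G_1,G_2)$. Almost surely $G_2$ has a right inverse $R$. For $x\in K$, the vector
\[
y=\sin t\,\bigl(\phi(x)-\sin t\;\varphi(x)-\cos t\;RG_1x\bigr)
\]
satisfies $G\Phi_t(x,y)=G_2\phi(x)$. When $t$ is near $\pi/2$, we have $|y|\leq t_0^2$ for all $x\in K$, and so $G\Phi_t(K')\supset G_2\phi(K)$. By \eqref{eq:gauss} and Fatou's lemma,
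\[
\V_d(\phi(K))\leq\liminf_{t\uparrow\pi/2}\V_d(\Phi_t(K')).
\]
Taking the infimum over the solid completes the proof.
\end{proof}

It remains to produce competitors for $q$. We use the rounded tubes of \cite{Miura2022,Miura2026}, now in any codimension, together with the elementary formula
\begin{equation}\label{eq:moment}
\int_{\Sph^\ell\cap\{\xi_0>0\}}\xi_0^{\,j}\,d\HH^\ell(\xi)=\frac{|\Sph^{\ell+j}|}{|\Sph^j|}\qquad(\ell,j\geq0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Regard $f$ as an immersion into $\R^N$, where $N=n+n'$. Put $d=m-1$ and $k=\ell=N-m$.

\emph{Step 1: Construction.}
Extend $f$ over an outer collar of $\partial\Sigma$. Let $r$ be the intrinsic distance to $\Sigma$ on the extended manifold. Fix a smooth convex function $\eta\geq0$ on $\R$ that vanishes exactly on $(-\infty,0]$. In the normal bundle of the extension, set
\[
\Omega_\eps\coloneqq\{(p,v):|v|^2/\eps^2+\eta(r(p)/\eps)\leq1\},\qquad F_\eps(p,v)\coloneqq f(p)+v.
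\]
For small $\eps$ this is an immersed solid with $f(\Sigma)\subset F_\eps(\inte\Omega_\eps)$. Its boundary consists of a tube over $\Sigma$ and a cap over the collar.

\emph{Step 2: The tube.}
At $v=\eps\xi$ there are $\ell-1$ principal curvatures equal to $1/\eps$. The other $m$ are bounded, and their sum is $-m\langle\mathbf H_f,\xi\rangle+O(\eps)$. Hence
\[
\eps^{\ell-1}\sigma_\ell^+\leq m\,(-\langle\mathbf H_f,\xi\rangle)_++O(\eps).
\]
The area element is $\eps^{\ell-1}(1+O(\eps))\,d\xi\,d\mu_f$. By \eqref{eq:moment}, the tube contributes at most $|\Sph^\ell|\frac m{2\pi}\int_\Sigma|\mathbf H_f|\,d\mu_f+o(1)$ to $\M(\Omega_\eps)$.

\emph{Step 3: The cap.}
Magnify by $1/\eps$ about a point of $\partial\Sigma$. The cap then converges smoothly, and uniformly in that point, to $\R^{m-1}\times\mathcal C$, where
\[
\mathcal C\coloneqq\{(r,v)\in[0,\infty)\times\R^\ell:|v|^2+\eta(r)=1\}.
\]
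The hypersurface $\mathcal C$ is convex, and its Gauss image is a hemisphere. Thus $\eps^\ell\sigma_\ell^+$ tends uniformly to the Gauss curvature $K_{\mathcal C}$, and the area element is $\eps^\ell(1+o(1))\,d\mu_{\mathcal C}\,d\mu_{\partial\Sigma}$. The cap contributes $\frac12|\Sph^\ell|\Vol(\partial\Sigma)+o(1)$.

Letting $\eps\to0$, we see that $q(f(\Sigma)\times\{0\})/|\Sph^k|$ is at most the right-hand side of \eqref{eq:main}. Proposition~\ref{prop:lipschitz} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
Use the same construction with $\Sigma=\Omega$, $f=(F,0)$ and $\ell=n'$, but now take $k=\ell+j$ and $d=n-1-j$. The tube has only $\ell-1$ nonzero principal curvatures, so it contributes nothing. The cap is parametrized by
\[
(F(p)+\eps r\nu(p),\,\eps v),\qquad p\in\partial\Omega,\quad(r,v)\in\mathcal C.
\]
Let $\xi_0\geq0$ be the $r$-component of the normal of $\mathcal C$, and let $\kappa_i$ be the principal curvatures of $\partial\Omega$. The principal curvatures of the cap are those of $\mathcal C$ divided by $\eps$, together with $\xi_0\kappa_i/(1+\eps r\kappa_i)$. If the full vector lies in $\Gamma_{\ell+j}$, the latter entries form a vector in $\Gamma_j$. Therefore
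\[
\eps^\ell\sigma_{\ell+j}^+\leq K_{\mathcal C}\,\xi_0^{\,j}\,\sigma_j^+(\kappa)+o(1)
\]
uniformly. Integrating and using \eqref{eq:moment}, we obtain
\[
q(F(\Omega)\times\{0\})\leq\frac{|\Sph^k|}{|\Sph^j|}\int_{\partial\Omega}\sigma_j^+\,d\mu.
\]
Proposition~\ref{prop:lipschitz} gives the assertion.
\end{proof}

\begin{AI}
This manuscript was written by an AI model and has not been refereed.
\end{AI}

\end{document}
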